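\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathcal{SL}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Arf}{\mathrm{Arf}}
\newcommand{\tr}[1]{\langle #1\rangle}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Commutativity and reversal of string links]{Commutativity and reversal of string links, and the higher-order Arf invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group of $C_k$-equivalence classes of $2$-string links is abelian if and only if $k\le 7$, which settles the case left open by Meilhan and Yasuhara. In fact, every $2$-string link is $C_7$-equivalent to its reverse. We deduce that the higher-order Arf invariants $\Arf_j$ of Conant, Schneiderman and Teichner vanish for all $j\ge2$, and that finite type concordance invariants classify string links up to $C_k$-concordance for all $k$. We also prove the Goussarov--Habiro conjecture for $k\le 11$ and any number of strings.
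\end{abstract}

\maketitle

\section{Introduction}

An \emph{$n$-string link} is a tangle of $n$ arcs in $D^2\times[0,1]$, the $i$th of which joins the $i$th marked point of the bottom disk to the $i$th marked point of the top disk. Under stacking, their isotopy classes form a monoid $\SL(n)$ with unit $\1$. Habiro \cite{H} showed that its quotient $\SL(n)/C_k$ by \emph{$C_k$-equivalence}, the relation generated by surgery along claspers of degree $k$, is a finitely generated nilpotent group.

Meilhan and Yasuhara \cite{MY} asked when this group is abelian. It is so if $n=1$ or $k\le2$, and it is not if $n,k\ge3$. They proved that $\SL(2)/C_k$ is abelian for $k\le6$ and, using work of Duzhin and Karev \cite{DK}, that it is not abelian for $k\ge8$. For $k=7$ they obtained commutativity under the assumption that the group has no $2$-torsion. We remove this assumption.

\begin{theorem}\label{abelian}
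The group $\SL(2)/C_7$ is abelian. Hence $\SL(n)/C_k$ is abelian if and only if $n=1$, or $k\le2$, or $n=2$ and $k\le7$.
\end{theorem}

The \emph{reverse} $\rho(L)$ of a $2$-string link $L$ is obtained by rotating $L$ through $180$ degrees about the \emph{axis}, the line through the midpoints of the strings of $\1$, and reversing the orientation of both strings. It is also asked in \cite{MY} whether a $\Z_2$-valued finite type invariant of degree $6$ can distinguish $L$ from $\rho(L)$. The answer is negative, for any coefficients.

\begin{theorem}\label{reverse}
Every $2$-string link is $C_7$-equivalent to its reverse. Hence no finite type invariant of degree $\le6$, with values in any abelian group, detects the orientation of $2$-string links.
\end{theorem}

The degree is optimal by \cite{DK}. For rational invariants, the second assertion was known from computations of Bar-Natan \cite{BNc}.

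The relation generated by $C_k$-equivalence and concordance is called \emph{$C_k$-concordance} \cite{MYft}. Conant, Schneiderman and Teichner \cite{CST1,CST3} showed that $C_k$-concordance to the unlink is governed by Milnor invariants together with a sequence of \emph{higher-order Arf invariants} $\Arf_j$, where $\Arf_1$ consists of the Arf invariants of the components. They conjectured that the $\Arf_j$ attain their known upper bound \cite[Conj.~1.17]{CST1}, and in particular are nontrivial. The first open case concerns two components in degree $6$, and Theorem \ref{reverse} allows us to disprove the conjecture.

\begin{theorem}\label{arf}
The invariant $\Arf_j$ is trivial for every $j\ge2$.
\end{theorem}

As in \cite{MY}, there are applications to finite type invariants. The next result answers a question of \cite{MYft} in all degrees. It was obtained in \cite{MY} for $n=2$ and $k\le8$.

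\begin{theorem}\label{ghc}
For all $n$ and $k$, two $n$-string links are $C_k$-concordant if and only if they share all finite type concordance invariants of degree less than $k$.
\end{theorem}

The same statement without concordance is the Goussarov--Habiro conjecture. It was proved for $k\le4$ by Massuyeau \cite{Ma}, for $k\le5$ in \cite{MYft}, and for $n=2$, $k=6$ in \cite{MY}. We do not settle it, but we extend its range.

\begin{theorem}\label{gh}
For all $n$ and all $k\le11$, two $n$-string links are $C_k$-equivalent if and only if they share all finite type invariants of degree less than $k$.
\end{theorem}

\begin{remark}
The idea of deducing commutativity from symmetry under $\rho$ is due to Meilhan and Yasuhara. The difficulty lies in two diagrams with no suitable symmetry, a tree of degree $5$ and a wheel of degree $6$. We reach them by combining symmetric string links of lower degree whose leading terms cancel. What remains is identified by Milnor invariants and by the torsion of Nozaki, Sato and Suzuki \cite{NSS}.
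\end{remark}

\section{Claspers}

\subsection{A brief review}

We refer to \cite{H} and \cite[\S2]{MY} for clasper calculus. Local knots are central in $\SL(2)$, so
\[ \SL(2)/C_7=G\times(\SL(1)/C_7)^2, \]
where $G$ consists of the classes whose two strings are $C_7$-trivial knots. Let $G_k\subset G$ be the subgroup of $C_k$-trivial classes, and set $\gr_k=G_k/G_{k+1}$. We have $[G_i,G_j]\subset G_{i+j}$ and $G_7=1$. The full twist $I$ is central and generates $\gr_1$, so $G_5$ is central. The map $\rho$ is an anti-automorphism of $G$. We call an element \emph{fixed} if it is fixed by $\rho$.

A \emph{diagram} is a connected Jacobi diagram on the two strings. Its legs are colored $x$ on the first string and $y$ on the second. In degree $k$, a diagram with $s$ legs has $k+1-s$ loops. We use the following standard facts \cite{H,CT2,O}.
\begin{itemize}
\item The group $\gr_k$ is generated by the diagrams of degree $k$ in which both colors occur, and the AS, IHX and STU relations hold. A simple $C_k$-graph represents its underlying diagram up to sign. Over $\Q$ there are no other relations, by the Kontsevich integral.
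\item The STU relation says that exchanging two consecutive legs changes a diagram by the diagram in which they are \emph{joined} to one new leg. The same rule describes, modulo $C_{k+k'+1}$, the exchange of a leaf of a $C_k$-graph with a leaf of a $C_{k'}$-graph. Crossing changes between their edges have no effect at this order.
\item On a diagram with $s$ legs, $\rho$ acts by reversing the order of the legs on each string and multiplying by $(-1)^s$.
\end{itemize}
Moreover, surgery along a clasper with a loop preserves the concordance class \cite{CT1,GL}. We often identify a clasper for $\1$ with the result of surgery along it.

Let $U_s\subset\gr_k$ be generated by the diagrams with at most $s$ legs. In $U_s/U_{s-1}$ the order of the legs is immaterial. We write $O(u)$ for the wheel whose legs spell the cyclic word $u$, and expand brackets in $u$ by the IHX relation.

\subsection{Symmetric claspers}

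A diagram is \emph{symmetric} if its graph has an involution which reverses the order of the legs on each string, and which exchanges two edges at each fixed trivalent vertex. If an unordered diagram has a color-preserving involution of the latter kind, with at most one fixed leg of each color, then it can be ordered so as to be symmetric.

\begin{lemma}\label{sym}
A symmetric diagram is represented, up to sign, by a clasper which is invariant under the rotation, and hence by a fixed element. Two symmetric diagrams are represented by disjoint invariant claspers if no string carries a fixed leg of both.
\end{lemma}

\begin{proof}
The fixed set of the involution consists of midpoints of edges and of disjoint edges. Place these disjointly on the axis, with the fixed leaves around the midpoints of the strings, and thicken them in a plane containing the axis. Place the other leaves, nodes and edges in pairs exchanged by the rotation. By general position, the result is embedded.
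\end{proof}

We call such claspers \emph{symmetric}.

\subsection{Calculus of diagrams}

Let $\D_s^\ell$ be the abelian group of connected unitrivalent graphs with $\ell$ loops and legs labelled $1,\dots,s$, modulo AS and IHX. Let $Y\in\D^0_3$ be the tripod, and let $t_{ij}$ be the operation which adds an edge between legs $i$ and $j$. Following Vogel \cite{V}, let $t$ replace a trivalent vertex by a triangle, with the sign given by $t_{12}Y=-tY$. Inserting a bubble in an edge is then $2t$.

The operation $t$ does not depend on the vertex, even over $\Z$. Indeed, by IHX, two adjacent vertices, with outer edges $1,2$ and $3,4$, are a difference of two trees, and on each of these $t_{12}$ and $t_{34}$ produce the same square.

Two-loop diagrams are generated by the theta graphs $\theta(u,v,w)$, whose edges carry the words $u,v,w$ of legs, all read from the same vertex. The symbol $\theta$ is symmetric in its arguments. Reversing all three words multiplies it by $(-1)^s$. For a letter $a$ we have
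\begin{equation}\label{theta}
\theta(au,v,w)+\theta(u,av,w)+\theta(u,v,aw)=0,
\end{equation}
and likewise with $a$ on the right. So the elements $[u|v]=\theta(u,v,\emptyset)$ generate. Note that
\[ [u|\emptyset]=\pm2tO(u),\quad [u|a]=\pm tO(ua),\quad [u|ab]-[u|ba]=\pm tO(u[a,b]). \]

\begin{lemma}\label{twoloop}
(1) The group $\D_3^2$ is generated by $t^2Y$.

(2) The group $\D_4^2/t\D^1_4$ is generated by $L_{12}$, $L_{13}$ and $L_{23}$, where $L_{ij}=[ij|kl]$ and $\{i,j,k,l\}=\{1,2,3,4\}$. Their sum is zero.

(3) Unordered two-colored diagrams with five legs and one or two loops are killed by $2$.
\end{lemma}

\begin{proof}
The generators in (1) and (2) come from the formulas above. For the relation in (2), empty the third edge of $\theta(4,\emptyset,123)$ using \eqref{theta}.

For (3), let $N$ be the subgroup of elements killed by $2$. Every cyclic word of length five in two letters equals its reverse, so $N$ contains the wheels and their multiples by $t$. By reversal, it contains $\theta(u,a,b)$ when $u$ is a palindrome, and $\theta(ab,ba,a)$. It remains to treat $[u|v]$ with $u$ of length three. Modulo $N$, the order of the two letters of $v$ is immaterial.

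If $u$ is a palindrome, apply \eqref{theta} to $\theta(u,a,b)$. Otherwise we may assume, by reversal, that $u=aab$ with $a\ne b$. From $\theta(ab,ba,a)=-[aab|ba]-[aba|ab]$ we get $[aab|ba]\in N$. Finally, emptying the third edge of $\theta(ab,v,a)$ on either side gives
\[ [aab|v]+[av|ab]=[aba|v]+[va|ab]. \]
For $v=aa$ or $v=bb$, the last three terms are already known to lie in $N$.
\end{proof}

Let $j:\D_4^\ell\to\D_3^{\ell+1}$ join legs $1$ and $2$, and set $Z=j([14|32])$.

\begin{lemma}\label{few}
(1) On $\D_4^\ell$ we have $t_{ij}=t_{kl}$ for complementary pairs, and $t_{12}+t_{13}+t_{23}=-2t$.

(2) For $1\le\ell\le3$ we have $\D_4^\ell=\sum t_{ij}\D_4^{\ell-1}$. Double transpositions act trivially on $\D_4^\ell$ for $\ell\le3$.

(3) The map $j$ is onto. The group $\D_3^3$ is generated by $t^3Y$ and $Z$, and $\D_3^4/t\D_3^3$ is finite of odd order.
\end{lemma}

\begin{proof}
(1) Draw a diagram $D$ with legs $i,j$ at the bottom and $k,l$ at the top. For a horizontal line meeting $r$ edges, consider $r\,tD$ plus the sum of all the ways to connect two of these edges by a new edge. By IHX and AS, this is unchanged when the line passes a vertex or an extremum. Hence $t_{ij}D=t_{kl}D$. The second identity follows from $t_{12}+t_{13}+t_{14}=-2t$, which is obtained by sliding one end of the new edge across $D$.

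(2) By IHX, all legs can be attached directly to the $\ell$ edges lying outside a spanning tree of the graph without its legs (to the circle, if $\ell=1$). If $\ell\le3$, two of the four legs are then adjacent. This proves the first claim. Double transpositions fix the trees with four legs and commute with the $t_{ij}$ by (1), whence the second.

(3) In the normal form just described, every leg is attached to a cycle, so $j$ is onto. Now work modulo $t$. We have $jt_{12}=0$, and $j$ is antisymmetric in the labels $1,2$. Thus $jL_{12}=0$ and $jL_{13}=-jL_{23}$, which deals with $\D_3^3$. Similarly, with $z=jt_{23}L_{23}$,
\[ jt_{23}L_{13}=-jt_{13}L_{23}=z,\qquad jt_{23}L_{12}=-2z, \]
so $z$ generates $\D_3^4/t\D_3^3$. Represent $L_{12}$ and $L_{23}$ by planar ladders with legs in the cyclic order $1,2,3,4$. Then $z$ and $jt_{23}L_{12}$ are both a pentagonal prism with one vertex removed, so they agree up to sign and a permutation of the legs. Hence $2z$ is also a generator.
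\end{proof}

\subsection{Generating sets}\label{sec:gen}

Let $3\le k\le6$. By STU, diagrams with two legs are combinations of diagrams with three legs. By Lemma \ref{few}(3), a diagram with legs $x,y,y$ has the form $D-D'$, where $D$ is a combination of diagrams with two legs of each color, and $D'$ is obtained by exchanging the $x$-legs. By Lemma \ref{few}(2), we may exchange the $y$-legs instead, and $\rho$ fixes $D$ and $D'$. Therefore
\begin{equation}\label{U3}
U_3 \text{ is the image of } \D_3^{k-2}, \text{ and } \rho \text{ acts trivially on it,}
\end{equation}
where the single leg may be put on whichever string we like. Likewise $\gr_2$ is generated by $Y$, with its single leg on either string \cite[\S3.1]{MY}.

Set $J=[x,y]$. Let $\tr u$ be the linear tree with a copy of $J$ at each end and the word $u$ of legs in between. By IHX, an unordered tree vanishes if it has two equal branches at a vertex and a further vertex beyond them. So for $k\ge3$ the $\tr u$ generate $\gr_k/U_k$, and the first two letters of $u$ commute, as do the last two. If $u$ is a palindrome, then $\tr u$ is symmetric, and it is killed by $2$ modulo $U_k$ when $u$ has odd length. We put
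\[ H=\tr\emptyset,\qquad T=\tr{xy},\qquad W=O(xxyxyy). \]

\begin{lemma}\label{gen}
For $2\le k\le5$, the group $\gr_k$ is generated by the following diagrams and those obtained by exchanging the colors. All of them except $T$ are symmetric, and each $U_s$ with $s\ge3$ is generated by those having at most $s$ legs.
\begin{itemize}
\item[$k=2$:] $Y$, $O(xy)$.
\item[$k=3$:] $H$, $tY$.
\item[$k=4$:] $\tr y$, $O(xyyy)$, $O(xxyy)$, $O(xyxy)$, $t^2Y$.
\item[$k=5$:] $T$, $\tr{yy}$, $O(xyyyy)$, $O(xxyyy)$, $O(xyxyy)$, $[x|yyy]$, $\theta(x,y,yy)$, $[xx|yy]$, $\theta(x,x,yy)$, $[xy|xy]$, $[xy|yx]$, $t^3Y$, $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Only the two-loop diagrams with four legs need comment. The first two in the list give $tO(xyyy)$ and $[yx|yy]$, by \eqref{theta}. The next two give $tO(xxyy)$, and the difference of the last two then gives $tO(xyxy)$.

The symmetry of $O(xyxy)$ is the half-turn, and those of the other wheels are reflections. For the theta graphs, reverse all words, or exchange two edges, or do both. For $t^iY$, insert each triangle next to the single leg. For $Z$, use the involution $(12)(34)$ of $[14|32]$.
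\end{proof}

\begin{lemma}\label{free}
The subgroup $U_4$ of $\gr_6$ has no $2$-torsion.
\end{lemma}

\begin{proof}
We show that $U_4\otimes\Z_{(2)}$ has $11$ generators and rank at least $11$.

By \eqref{U3} and Lemma \ref{few}(3), two generators suffice for $U_3$. Let $V=\Z^3/(1,1,1)$, with the permutation action of $S_3$. By Lemmas \ref{twoloop} and \ref{few}, the successive quotients of $\D_4^3\supset t\D_4^2\supset t^2\D_4^1\supset0$ are quotients of $V\otimes V$, of $V$, and of the permutation module on the three squares. Over $\Z_{(2)}$, their coinvariants need $1,0,1$ generators under $S_3$, and $2,1,2$ generators under a transposition. So the colorings $xyyy$, $xxxy$ and $xxyy$ contribute $2$, $2$ and $5$ generators.

By the Poincar\'e--Birkhoff--Witt theorem \cite{BN}, the rank can be computed on unordered diagrams. The rational spaces of connected \emph{uncolored} diagrams have dimension $2$ in degree $5$ with two legs, and in degree $6$ with two or with four legs \cite{BN,BNc}. Forgetting colors, we see that $xy$, $xyyy$ and $xxxy$ each contribute at least $2$.

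For $xxyy$, let $\psi$ add an edge between the $x$-legs, and consider $t^{3-i}\psi^iH$ for $0\le i\le3$. The $\mathfrak{sl}_N$ weight system turns these into operators on $\mathrm{Sym}^2\mathfrak{sl}_N$, which act on the square of a highest root vector by $\pm2^{i+1}N^{3-i}$. So they are independent. Gluing the two $y$-legs into an edge sends them all to multiples of $t^3O(xx)$, although this operation maps onto the two-dimensional space in degree $5$. Hence $xxyy$ contributes at least $5$.
\end{proof}

\section{The group of $C_7$-equivalence classes of $2$-string links}

Let $F$ be the free group on the meridians $x,y$, based on the axis between the strings, and put $\xi=x-1$, $\eta=y-1$. The rotation acts on $F$ by inverting $x$ and $y$. We denote this automorphism by $\rho$ as well.

\subsection{Milnor invariants}

A $2$-string link acts on the nilpotent quotients of $F$ \cite{HL}, and hence on the completion of $F'/F''$. This is a free module on $J$ over the commutative ring $\Z[[\xi,\eta]]$, so $L$ acts by a unit $\gamma(L)$. The invariant $\gamma$ is multiplicative, and $\gamma(I)=xy$ for a suitable handedness of $I$.

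The leading term of a longitude of a tree is the sum of the brackets obtained by rooting the tree at the legs of that color \cite{HMa}. For $\tr u$ with $u$ of even length, the middle legs contribute to $F''$ only, and the two longitudes are $\pm2\eta\,u(\xi,\eta)J$ and $\mp2\xi\,u(\xi,\eta)J$. Hence
\begin{equation}\label{gamma}
\gamma(\tr u)=1\pm2\xi\eta(\xi+\eta)\,u(\xi,\eta)+\text{higher terms}.
\end{equation}

\begin{lemma}\label{milnor}
(1) If $g\in G_k$, with $k\le5$, has vanishing Milnor invariants of length $\le6$, then its class lies in $U_k$.

(2) If $\gamma(g)\equiv1$ modulo degree $6$, then the Milnor invariants of $g$ of length $\le6$ vanish.
\end{lemma}

\begin{proof}
For $k=1,3,5$, the leading terms of $\gamma$ on the tree generators are independent by \eqref{gamma}. For $k=2$ and $k=4$, the tree generators $Y$ and $\tr x,\tr y$ are killed by $2$ modulo $U_k$, and are detected independently by the Milnor invariants of length $k+2$ modulo $2$, see \cite[\S5]{MYft} or \cite[\S5]{CST1}. This proves (1). The first nonvanishing Milnor invariants of any string link are those of a rational combination of trees \cite{HMa}, so (2) follows as well.
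\end{proof}

\subsection{The torsion}

Embed the twice-punctured disk in a surface $\Sigma$ of genus two with one boundary component, so that $x,y$ are part of a basis of $\pi_1\Sigma$. The zero-framed exterior of a string link with linking number zero extends to a homology cylinder over $\Sigma$. The logarithm of its non-commutative Reidemeister--Turaev torsion is a rational series in cyclic words. Let $\tau$ be the part of this series of degree $\le6$ in the letters $\xi,\eta$. We use the following results of \cite{NSS} (\S3, Theorems 1.2 and 1.3, and \S6).
\begin{enumerate}
\item[(T1)] The torsion is a crossed homomorphism for the action of homology cylinders on the completed group ring of $\pi_1\Sigma$.
\item[(T2)] Surgery along a clasper with $d$ nodes does not change the torsion in degrees $<d$. The change in degree $d$ is given by the Enomoto--Satoh trace and the one-loop part of the LMO homomorphism.
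\item[(T3)] Surgery along a clasper with two or more loops does not change the torsion.
\item[(T4)] Surgery along a wheel multiplies the torsion by $(1+w)(1+\overline w)$, where the bar inverts group elements and $w=\pm\sum_S(-1)^{|S|}c_S$. Here $S$ runs over the sets of leaves, and $c_S$ goes once around the wheel with a detour around each leaf in $S$, in the direction determined by the framing.
\end{enumerate}
Both terms in (T2) vanish for a tree whose leaves have zero intersection numbers, as do $x$ and $y$. So the part of $\tau$ of degree $<k$ is invariant under $C_k$-equivalence. In particular $\tau$ is defined on $G_2$, and starts in degree $k$ on $G_k$. By (T1), we have $\tau(gh)=\tau(g)+\tau(h)$ if $g$ is a clasper with a loop, since $g$ then acts trivially. The same holds if $g,h\in G_4$, since the action of $g$ then changes $\tau(h)$ only in degrees $\ge 4+3$.

Let $c_m$ denote the coefficient of the cyclic word $m$. Put
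\[ A=\xi^2\eta\xi\eta^2,\quad P=\xi\eta^2\xi\eta^2,\quad Q=\xi^2\eta\xi^2\eta,\qquad \Lambda=c_A-c_P-c_Q, \]
and $\lambda=\Lambda\circ\tau$. Since $\rho(\xi)=-\xi+\xi^2-\cdots$, and likewise for $\eta$, we have
\begin{equation}\label{coef}
\begin{aligned}
c_A\circ\rho&=c_A+c_{\xi\eta\xi\eta^2}+c_{\xi^2\eta\xi\eta}+2c_{\xi\eta\xi\eta},\\
c_P\circ\rho&=c_P+c_{\xi\eta\xi\eta^2}+c_{\xi\eta\xi\eta},\\
c_Q\circ\rho&=c_Q+c_{\xi^2\eta\xi\eta}+c_{\xi\eta\xi\eta}.
\end{aligned}
\end{equation}
Thus $\Lambda$ is an integer-valued class function on $F$ with $\Lambda\circ\rho=\Lambda$.

On $\gr_6=G_6$, the map $\tau$ vanishes on $U_5$ and sends a wheel to $\pm$ the sum of its word and the reversed word. So $\lambda(W)=\pm1$, while $\lambda=\pm2$ on $O(xyyxyy)$ and $O(xxyxxy)$, and $\lambda=0$ on the other wheels. The values of $c_P\circ\tau$ on wheels are all even.

\begin{lemma}\label{trees}
On the symmetric trees $\tr{xxx},\tr{xyx},\tr{yxy},\tr{yyy}$, which generate $\gr_6/U_6$, the values of $\lambda$ are even integers. The values of $c_P\circ\tau$ are integers, odd only for $\tr{yxy}$.
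\end{lemma}

\begin{proof}
Let $D$ be one of these trees. Reversing the order of its legs gives $-D$. By STU, $2D$ is therefore congruent modulo $U_5$ to the sum of the diagrams $D_{ij}$ obtained by joining two legs $i,j$ of the same color. Two pairs exchanged by the symmetry give equal terms, because the symmetry reverses both the sign of $D$ and the order of the pair. Hence $\tau(D)$ is the sum of $\frac12\tau(D_{ij})$ over the invariant pairs, and of one $\tau(D_{ij})$ for each other orbit.

For $D=\tr{yxy}$, number the legs $xyyxyyx$ from $1$ to $7$ along the tree. Up to sign, the invariant pairs give
\begin{gather*}
D_{17}=O(xyyxyy),\qquad D_{26}=O(xyxyxy),\\
D_{35}=O(yJxJ)=2W-O(xyxyxy)-O(xxxyyy).
\end{gather*}
They contribute $\pm1\pm1$ to $\lambda$, and $\pm1$ to $c_P\circ\tau$. The other orbits give $D_{14}$, which has only two $x$-legs, and, modulo $2$,
\begin{align*}
D_{23}&=O(yx[x,[y,J]])\equiv W+O(xxxyyy),\\
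D_{25}&=O(yxyxJ)\equiv W+O(xyxyxy).
\end{align*}
Their total contribution to either invariant is even.

For $D=\tr{yyy}$, the wheel $W$ cannot occur. Among the invariant pairs, only $D_{35}=\pm O(yJyJ)$ involves $O(xyyxyy)$, with coefficient $\pm2$. So both invariants are even.

Exchanging the colors shows that $\lambda$ is even on the other two trees. Their terms $D_{ij}$ have at least three $x$-legs, so $c_P\circ\tau$ vanishes on them.
\end{proof}

\subsection{Reversal in degree six}

\begin{lemma}\label{odd}
There is a fixed element of $G_6$ on which $\lambda$ is odd.
\end{lemma}

\begin{proof}
Let $R$ be a symmetric clasper for $O(xyxy)$ whose loop is a small circle around the axis between the strings, with edges running straight to the leaves. The rotation preserves the direction of the loop and inverts $x$ and $y$, so opposite leaves carry inverse elements. In (T4), the curve $c_S$ is therefore conjugate to $[x,y]^{\pm1}$ when $S$ contains all four leaves. Otherwise it is conjugate to some $x^iy^j$, on which $\Lambda$ vanishes. Expanding, we find $\Lambda(xyx^{-1}y^{-1})=0$ and $\Lambda(yxy^{-1}x^{-1})=1$. Hence $\lambda(R)=\pm1$.

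Suppose instead that the symmetry of a wheel is a reflection. Then $\rho(c_S)$ is conjugate to $c_{\rho(S)}^{-1}$, so $\Lambda(w+\overline w)=2\Lambda(w)$ is even. If the wheel has five leaves, this is its value of $\lambda$. For $O(xyy)$, the term $-\frac12(w^2+\overline w^2)$ of the logarithm adds exactly $1$.

Let $D$ be a symmetric clasper for $O(xyy)$ whose loop lies between the strings. Let $D'$ be obtained by rerouting the edge between the two $y$-nodes symmetrically, so that it crosses the axis on the far side of the first string. The two claspers are $C_4$-equivalent, so $E=D'D^{-1}$ lies in $G_4$. It commutes with $D$, and is therefore fixed. By the previous paragraph, $\lambda(E)$ is even. The rerouting inserts $x^{\pm1}$ between the two $y$-leaves in each $c_S$. So $\tau(E)$ has leading term $\pm2\xi\eta\xi\eta$, as does $\tau(R)$.

Choose the sign so that these terms cancel in $RE^{\pm1}$. This element has vanishing Milnor invariants, so its class lies in $U_4$ by Lemma \ref{milnor}. The four wheels of degree $4$ have independent torsion, so the class lies in $U_3$. Multiplying by a power of a symmetric clasper for $t^2Y$, we get an element of $G_5$, whose class lies in $U_5$ by Lemma \ref{milnor} again. By Lemma \ref{gen}, we reach $G_6$ after multiplying by powers of symmetric wheels with five leaves and of symmetric claspers with at least two loops.

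All the factors are fixed and lie in the abelian group $G_4$, so the product is fixed. Only $R$ has odd $\lambda$.
\end{proof}

\begin{proposition}\label{six}
Every element of $G_6$ is fixed.
\end{proposition}

\begin{proof}
In $\gr_6$, the quotients $U_7/U_6$ and $U_5/U_4$ are killed by $2$, by Section \ref{sec:gen} and Lemma \ref{twoloop}(3). Together with \eqref{U3}, this shows that $(1-\rho)U_s\subset U_{s-1}$ for all $s$. Since $(1-\rho)^m=2^{m-1}(1-\rho)$, the image of $1-\rho$ is a $2$-group. By Lemma \ref{free}, an element $z$ is therefore fixed as soon as $(1-\rho)z\in U_4$. In particular, $U_5$ is fixed.

Up to reflection and exchange of colors, the wheels other than $W$ are
\[ xyyyyy,\quad xxyyyy,\quad xyyxyy,\quad xxxyyy,\quad xyxyxy,\quad xyxyyy. \]
The first five are symmetric. The last has a reflection fixing two $y$-legs. Put these next to each other, and order the other legs symmetrically around them. Then $\rho$ simply exchanges the two legs, so $1-\rho$ sends the wheel to $\pm\theta(xy,xy,y)\equiv\mp2[yxy|xy]$, which lies in $U_4$. So this wheel is fixed too.

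Thus $\gr_6=N+\Z W$, where $N$ is generated by $U_5$, the wheels other than $W$, and the four symmetric trees. The subgroup $N$ is fixed, and $\lambda$ is even on it by Lemma \ref{trees}. By Lemma \ref{odd}, an odd multiple of $W$ is fixed. Since the order of $(1-\rho)W$ is a power of $2$, the wheel $W$ is fixed.
\end{proof}

\subsection{Abelian case: $k=7$}

\begin{proof}[Proof of Theorem \ref{abelian}]
We first note that every $z\in G_5$ whose class lies in $U_5+2\,\gr_5$ is fixed. Indeed, $U_5$ has fixed generators by Lemma \ref{gen}. For $g\in G_5$, the element $g\rho(g)$ is fixed and represents twice the class of $g$ modulo $U_5$. So $z$ is a fixed element times an element of $G_6$, and Proposition \ref{six} applies.

Let $a$ and $b$ be disjoint symmetric claspers of degrees $i$ and $j$, with $i+j\ge5$. Surgery along $a\cup b$ gives a fixed element $abz$, where $z\in G_{i+j}$ is central. Thus $abz=ba\rho(z)$, and $a$ commutes with $b$ whenever $z$ is fixed. Since $I$ and $G_5$ are central and $\gr_2$ is cyclic, there are three cases to consider.

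\textbf{Case $(3,3)$}: The tree $H$ has no fixed leg, so Lemma \ref{sym} applies to $H$ and $tY$. Here $z\in G_6$ is fixed.

\textbf{Case $(2,4)$}: By STU, $O(xyyy)$ is the difference of two symmetric orderings of $\tr y$, and similarly for $O(xxxy)$. So $\gr_4$ is generated by symmetric diagrams with at most one fixed leg. Put the fixed leg of $Y$ on the other string. Again $z\in G_6$ is fixed.

\textbf{Case $(2,3)$}: By the previous cases, the commutator depends only on the classes in $\gr_2$ and $\gr_3$. For $Y$ and $tY$, put the fixed legs on different strings. The class of $z$ is then a sum of diagrams with a loop, and lies in $U_5$.

For $Y$ and $H$, let $Y$ have legs $x,x,y$, placed between those of $H$. Moving the lower legs of $H$ above $Y$ expresses the class of $z$ as a sum of three trees. Modulo $U_5$, the two coming from the $x$-legs agree up to sign. The third vanishes, since it has two $x$-legs at one vertex. So the class of $z$ lies in $U_5+2\,\gr_5$.

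Hence $G$ is abelian, and so is $\SL(2)/C_7$. The other cases of the theorem are in \cite{MY}.
\end{proof}

\subsection{Reversal in general}

\begin{proof}[Proof of Theorem \ref{reverse}]
The fixed elements now form a subgroup of $G$. It contains $I$, $G_6$ and all the generators of Lemma \ref{gen}, except possibly $T$.

Let $B_m$ be the rational tangle obtained from $I$ by twisting the two ends of the second string $m$ full turns about the axis. This twist commutes with the rotation, so $B_m$ is fixed. Let us compute $\gamma(B_m)$.

The bottom meridians $x,y_0$ of $I$ and its top meridians $x',y_0'$ are related by conjugation by $xy_0$. In additive notation, their commutators are thus $J_0$ and $xyJ_0$. The twisting conjugates $y_0$ and $y_0'$ by $c^m$, where $c=y_0y_0'^{-1}=x^{-1}x'$ represents $-J_0$. This adds $m\xi\eta J_0$ to both commutators. Hence
\[ \gamma(B_m)=\frac{xy+m\xi\eta}{1+m\xi\eta},\qquad
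\gamma(B_0B_1^{-2}B_2)=1+2\xi^2\eta^2(\xi+\eta)+\text{higher terms}. \]
By \eqref{gamma} and Lemma \ref{milnor}(2), one of the two elements $g=B_0B_1^{-2}B_2T^{\pm1}$ has vanishing Milnor invariants of length $\le6$. Applying Lemmas \ref{milnor}(1) and \ref{gen} in degrees $1$ to $5$, we write $g$ as a product of powers of symmetric claspers with loops and an element of $G_6$. So $g$ is fixed, and therefore so are $T$ and all of $G$.

It remains to treat local knots. Let $K(L)$ be the knot obtained by connecting the two top ends and the two bottom ends of $L$, oriented by the first string. Then $K(\rho(L))$ is the reverse of $K(L)$, so it suffices to see that $K$ maps $G$ onto $\SL(1)/C_7$. Any tree for the unknot can be slid so as to meet both strings. Moreover, for $z\in G_k$, the knot $K(Lz)$ is $C_{k+1}$-equivalent to $K(L)\#K(z)$. Surjectivity follows by induction on $k$.
\end{proof}

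\section{$C_k$-concordance and the higher-order Arf invariants}

\subsection{A relation in degree six}

\begin{proposition}\label{slice}
There is a $C_6$-trivial $2$-string link which is concordant to $\1$, and whose class in $\gr_6/U_6$ has odd coefficient on $\tr{yxy}$.
\end{proposition}

\begin{proof}
By Theorem \ref{reverse}, we have $(1-\rho)T=0$ in $\gr_5$. By STU, this element is congruent modulo $U_4$ to the sum of the six diagrams obtained by joining two legs of the same color. Signs are irrelevant by Lemma \ref{twoloop}(3). The three pairs of $x$-legs give
\[ O(xy[y,J]),\qquad O(xJyy),\qquad O(xyxyy). \]
The first two both equal $O(xxyyy)+O(xyxyy)$, and cancel. The $y$-legs are treated by exchanging the colors. Therefore
\begin{equation}\label{rel}
O(xyxyy)+O(xxyxy)\in U_4\subset\gr_5 .
\end{equation}
So the product of claspers for these two wheels, and of suitable claspers with at least two loops, is a $C_6$-trivial string link $L$. It is concordant to $\1$, since every factor has a loop.

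The word $P$ equals its reverse, so \eqref{coef} gives
\[ c_P(w+\overline w)=2c_P(w)+c_{\xi\eta\xi\eta^2}(w)+c_{\xi\eta\xi\eta}(w). \]
This is odd for the first wheel and even for the second. By (T3) and (T4), $c_P(\tau(L))$ is odd. Since $c_P\circ\tau$ is even on $U_6$, Lemma \ref{trees} concludes the proof.
\end{proof}

\begin{remark}
Dogolazky and Kneissler found an element of order two among chord diagrams of degree $5$ on two strings, and Stanford \cite{St} found by computer that it vanishes in the Vassiliev filtration. Relation \eqref{rel} is presumably the same phenomenon. We have not checked this, and do not use it.
\end{remark}

\subsection{Proof of Theorem \ref{arf}}

Let $\mathsf W_5$ be the group of $2$-component links bounding a Whitney tower of order $5$, modulo Whitney tower concordance of order $6$. Let $\mathsf L_j$ be the degree $j$ part of the free Lie ring on the components. We use the following results of Conant, Schneiderman and Teichner.
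\begin{enumerate}
\item Clasper surgery on the unlink maps the group of unordered trees of degree $6$ onto $\mathsf W_5$. A link which is $C_7$-concordant to the unlink is zero in $\mathsf W_5$ \cite{CST1,CST3}.
\item The Sato--Levine invariant maps the kernel of the Milnor invariants on $\mathsf W_5$ onto $\Z_2\otimes\mathsf L_4$. Its kernel is isomorphic to the range of $\Arf_2$ \cite[\S5]{CST1}.
\item For any number of components, the range of $\Arf_2$ is a quotient of $\Z_2\otimes\mathsf L_2$, and is generated by Bing doubles of knots together with trivial components. If $\Arf_2$ is trivial, then so is $\Arf_j$ for all $j\ge2$ \cite[Lem.~13, Prop.~14]{CST2}.
\end{enumerate}
By (1) and Section \ref{sec:gen}, the group $\mathsf W_5$ is generated by four elements killed by $2$. In particular, the Milnor invariants vanish on it. Proposition \ref{slice} gives a nontrivial relation among these generators, because $L$ and all claspers with loops are concordant to $\1$. So $\mathsf W_5$ has at most $8$ elements.

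Now $\mathsf L_4$ has rank $3$, so the surjection in (2) is an isomorphism. Thus $\Arf_2$ is trivial for two components, and (3) gives the theorem. \qed

\begin{corollary}\label{trivial}
An $n$-string link is $C_k$-concordant to $\1$ if its Milnor invariants of length $\le k+1$ and the Arf invariants of its strings vanish.
\end{corollary}

\begin{proof}
The obstructions for the closure to bound a Whitney tower of order $k-1$ are its Milnor invariants of length $\le k$, its Sato--Levine invariants, which are determined by Milnor invariants of length $\le k+1$, and the $\Arf_j$ \cite{CST1}. They all vanish, so the closure is $C_k$-concordant to the unlink \cite{CST3}.

Suppose that two string links have concordant, respectively $C_k$-equivalent, closures. Up to this relation, they then differ by the action of a $2n$-string link which stabilizes $\1$, see \cite{HL} and \cite{HMe} respectively. So if one of them is $C_k$-concordant to $\1$, so is the other. Apply this to each step of the $C_k$-concordance.
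\end{proof}

\appendix

\section{Proofs of Theorems \ref{ghc} and \ref{gh}}

In both theorems the `only if' part is \cite[Cor.~6.8]{H}. For the converse we follow Massuyeau \cite{Ma} in viewing the question as a dimension subgroup problem, and we use polynomial maps in the sense of Lazard and Leibman \cite{Le}.

Let $\Gamma$ be a quotient group of some $\SL(n)/C_N$, and let $\Gamma_j$ be the image of the $C_j$-trivial string links. By \cite[Prop.~6.10]{H}, the image in $\Z\Gamma$ of the $k$th term of the Vassiliev filtration is spanned by the products $(g_1-1)\cdots(g_r-1)$ with $g_i\in\Gamma_{k_i}$ and $\sum k_i\ge k$.

Fix weights $k_1,\dots,k_r\ge1$. For a nonempty $S\subset\{1,\dots,r\}$ and $\e\in\{0,1\}^r$, put $k_S=\sum_{i\in S}k_i$ and $\e_S=\prod_{i\in S}\e_i$. Call a map $\{0,1\}^r\to\Gamma$ \emph{admissible} if it lies in the group generated by the maps $g^{\e_S}$ with $g\in\Gamma_{k_S}$. Since $[g^{\e_S},h^{\e_{S'}}]=[g,h]^{\e_{S\cup S'}}$, an admissible map can be written
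\[ f=\prod_S g_S^{\e_S},\qquad g_S\in\Gamma_{k_S}, \]
with the sets $S$ ordered by increasing size. If $f$ takes its values in a subgroup, then all $g_S$ lie in that subgroup, by induction on $S$.

The map $g_1^{\e_1}\cdots g_r^{\e_r}$ is admissible. Hence a function $v$ on $\Gamma$ is a finite type invariant of degree $<k$ provided that, for all admissible $f$ with $\sum k_i\ge k$, the coefficient of $\e_1\cdots\e_r$ in $v\circ f$ vanishes.

Let $\Gamma=M_1\supset\dots\supset M_{m+1}\supset\Gamma_{m+1}$ be normal subgroups. Suppose that, for $j\le m$, the group $M_j/M_{j+1}$ is free abelian and $M_{j+1}\subset\Gamma_j\subset M_j$. Choose $u_{ji}\in M_j$ forming a basis of $M_j/M_{j+1}$, and integers $d_{ji}\ge0$ such that the $u_{ji}^{d_{ji}}$ generate $\Gamma_j/M_{j+1}$. Each $g\in\Gamma$ has a unique expression
\[ g=\Big(\prod_j\prod_i u_{ji}^{a_{ji}(g)}\Big)\nu(g),\qquad \nu(g)\in M_{m+1}. \]

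\begin{lemma}\label{poly}
The function $a_{ji}$ has degree $\le j$, and its reduction modulo $d_{ji}$ has degree $<j$. If $f$ is admissible, then so is $\nu\circ f$.
\end{lemma}

\begin{proof}
Suppose that removing from $f$ the factors with first index less than $j$ leaves an admissible map $\prod g_S^{\e_S}$. Then $g_S\in M_j\cap\Gamma_{k_S}$, and $a_{ji}\circ f=\sum_S a_{ji}(g_S)\e_S$. The integer $a_{ji}(g_S)$ vanishes if $k_S>j$, and is divisible by $d_{ji}$ if $k_S=j$. This gives the two bounds. As $u_{ji}\in\Gamma_{k_S}$ when $k_S<j$, it also shows that $u_{ji}^{a_{ji}(g_S)}\in\Gamma_{k_S}$ for every $S$. So $u_{ji}^{a_{ji}\circ f}$ is admissible, and the induction continues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ghc}]
For $k\le2$ the linking numbers suffice, so let $k\ge3$. Let $\Gamma$ be the group of string links modulo equality of Milnor invariants of length $\le k+1$. Let $M_j$ be defined by the vanishing of those of length $\le j$, and take $m=k$. Local knots do not affect Milnor invariants, so Corollary \ref{trivial} gives $M_{j+1}\subset\Gamma_j$. Thus Lemma \ref{poly} applies.

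If $L$ and $L'$ share all concordance invariants of degree $<k$, then they share the $a_{ji}$ for $j<k$, the $a_{ki}$ modulo $d_{ki}$, and the Arf invariants of their strings. So $L'=Lz$ in $\Gamma$ for some $C_k$-trivial $z$. By Corollary \ref{trivial}, $L'$ is $C_k$-concordant to $Lz$, and hence to $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gh}]
By \cite{MYft}, for $k\le5$ the theorem holds and $\SL(n)/C_k$ is torsion-free. Let $6\le k\le11$ and $\Gamma=\SL(n)/C_k$. Then Lemma \ref{poly} applies with $m=4$ and $M_j=\Gamma_j$. By induction on $k$, it suffices to separate $g$ from $gz$ by an invariant of degree $<k$, where $1\ne z\in\Gamma_{k-1}$.

Choose a homomorphism $\chi:\Gamma_{k-1}\to\Q/\Z$ with $\chi(z)\neq0$. If $k\le10$, then $\Gamma_5$ is abelian, and we set $b=0$. If $k=11$, then $\chi([u,v])$ is an alternating form on $\Gamma_5/\Gamma_6$. Since this group is a sum of cyclic groups, we can write the form as $b(u,v)-b(v,u)$, with $b$ bilinear on $\Gamma_5/\Gamma_6$.

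Give $\Q/\Z\times\Gamma_5$ the product $(s,u)(s',v)=(s+s'-b(u,v),uv)$. The character $(s,u)\mapsto s+\chi(u)$ of the central subgroup $\Q/\Z\times\Gamma_{k-1}$ kills all commutators. As $\Q/\Z$ is divisible, it extends to the whole group. We obtain an extension $q:\Gamma_5\to\Q/\Z$ of $\chi$ with $q(uv)=q(u)+q(v)+b(u,v)$.

Let $f$ be admissible with $\sum k_i\ge k$, and write $\nu\circ f=\prod g_S^{\e_S}$. Then
\[ q\circ\nu\circ f=\sum_S q(g_S)\e_S+\sum_{S<S'}b(g_S,g_{S'})\e_{S\cup S'}. \]
If $S$ is the whole index set, then $g_S=1$. If $S\cup S'$ is the whole set and $k=11$, then one of $k_S,k_{S'}$ is at least $6$, so $b(g_S,g_{S'})=0$. Hence $q\circ\nu$ has degree $<k$. Its values on $g$ and $gz$ differ by $\chi(z)\neq0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BN} D. Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995).
\bibitem{BNc} D. Bar-Natan, \emph{Some computations related to Vassiliev invariants}, preprint (1996).
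\bibitem{CST1} J. Conant, R. Schneiderman, P. Teichner, \emph{Whitney tower concordance of classical links}, Geom. Topol. 16 (2012).
\bibitem{CST2} J. Conant, R. Schneiderman, P. Teichner, \emph{Milnor invariants and twisted Whitney towers}, J. Topol. 7 (2014); arXiv:1102.0758.
\bibitem{CST3} J. Conant, R. Schneiderman, P. Teichner, \emph{Clasper concordance, Whitney towers and repeating Milnor invariants}, arXiv:2005.05381.
\bibitem{CT1} J. Conant, P. Teichner, \emph{Grope cobordism of classical knots}, Topology 43 (2004).
\bibitem{CT2} J. Conant, P. Teichner, \emph{Grope cobordism and Feynman diagrams}, Math. Ann. 328 (2004).
\bibitem{DK} S. Duzhin, M. Karev, \emph{Detecting the orientation of long links by finite type invariants}, arXiv:math/0507015.
\bibitem{GL} S. Garoufalidis, J. Levine, \emph{Concordance and 1-loop clovers}, Algebr. Geom. Topol. 1 (2001).
\bibitem{HL} N. Habegger, X.-S. Lin, \emph{On link concordance and Milnor's $\overline\mu$ invariants}, Bull. London Math. Soc. 30 (1998).
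\bibitem{HMa} N. Habegger, G. Masbaum, \emph{The Kontsevich integral and Milnor's invariants}, Topology 39 (2000).
\bibitem{HMe} N. Habegger, J.-B. Meilhan, \emph{On the classification of links up to finite type}, arXiv:0804.3548.
\bibitem{H} K. Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. 4 (2000).
\bibitem{Le} A. Leibman, \emph{Polynomial mappings of groups}, Israel J. Math. 129 (2002).
\bibitem{Ma} G. Massuyeau, \emph{Finite-type invariants of 3-manifolds and the dimension subgroup problem}, J. London Math. Soc. 75 (2007).
\bibitem{MYft} J.-B. Meilhan, A. Yasuhara, \emph{Characterization of finite type string link invariants of degree $<5$}, Math. Proc. Cambridge Philos. Soc. 148 (2010).
\bibitem{MY} J.-B. Meilhan, A. Yasuhara, \emph{Abelian quotients of the string link monoid}, arXiv:1301.3001.
\bibitem{NSS} Y. Nozaki, M. Sato, M. Suzuki, \emph{A non-commutative Reidemeister--Turaev torsion of homology cylinders}, Trans. Amer. Math. Soc. 376 (2023); arXiv:2206.13019.
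\bibitem{O} T. Ohtsuki, \emph{Quantum invariants}, World Scientific (2002), Appendix E.
\bibitem{St} T. Stanford, \emph{Some computational results on mod 2 finite-type invariants of knots and string links}, arXiv:math/0405528.
\bibitem{V} P. Vogel, \emph{Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra 215 (2011).
\end{thebibliography}

\end{document}
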